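\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\UHP}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\de}{\mathrm d}
\newcommand{\Alg}{\mathcal A}
\newcommand{\Fou}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Cantor spectrum of thin quantum wave guides]{Cantor spectrum of
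  thin periodic quantum wave guides in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the solution of the Ten Martini problem is stable under
  small analytic perturbations in the rotation algebra, including
  energy-dependent ones of infinite range. This is applied to thin planar
  networks over a rectangular lattice. For every irrational flux, the
  magnetic Neumann Hamiltonian of a network of small positive width has
  Cantor spectrum in a given bounded energy window avoiding the Dirichlet
  eigenvalues of the edges. For networks with fourfold symmetry this
  spectrum has measure zero. We obtain the same conclusions for the lowest
  band of Dirichlet networks and for Landau levels split by a weak periodic
  potential.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a charged particle on a plane lattice in a homogeneous
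magnetic field is among the best known fractals in physics. Hofstadter's
picture~\cite{Ho} concerns Harper's difference operator. For this operator
and its anisotropic version, the almost Mathieu operator, the spectrum is a
Cantor set for every irrational flux. This is the Ten Martini problem,
settled by Puig~\cite{Pu} for Diophantine fluxes and by Avila and
Jitomirskaya~\cite{AJ} in general. In the isotropic case the spectrum has
measure zero~\cite{La,AK1}. These results pass to the square-lattice quantum
graph, which reduces exactly to Harper's operator~\cite{BGP}; for the
hexagonal graph see~\cite{BHJ}.

The structures in which the butterfly is sought experimentally,
cf.~\cite{Al}, are neither discrete nor one-dimensional. Exner and
Post~\cite{EP}, extending~\cite{KZ,RS}, proved that the spectrum of a
magnetic ``fat graph'' converges to that of its skeleton, also in the
non-compact case. They stressed the consequence that fractal graph spectra
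leave a trace in systems of finite thickness. At a fixed thickness, however,
convergence guarantees only finitely many gaps in a bounded window. It leaves
open whether the fractal belongs to the wave guide or only to its idealisation.

For partial differential operators the closest result is due to Helffer and
Sj\"ostrand~\cite{HS1,HS3}. They reduced periodic magnetic Schr\"odinger
operators in semiclassical regimes to perturbations of Harper's operator.
Assuming fourfold symmetry, they obtained Cantor spectrum of measure zero
when all partial quotients of the flux are sufficiently large. Such fluxes
form a null set. On the discrete side, Ge, Jitomirskaya and You~\cite{GJY}
proved Cantor spectrum for all irrational frequencies for a class of
one-dimensional Schr\"odinger operators which includes small analytic
perturbations of the potential of the non-critical almost Mathieu operator.
The operators arising from a continuum model are not of this type. They have
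infinite range in both lattice directions, they depend non-linearly on the
energy, and on a square lattice they lie at or near the critical coupling.

Our aim is to prove Cantor spectrum for such continuum models \emph{for
every irrational flux}. We treat Neumann networks with junctions of
arbitrary shape and an arbitrary continuous periodic potential
(Theorem~\ref{thm:neu}), the lowest band of Dirichlet networks
(Theorem~\ref{thm:dir}), and, as a by-product, Landau levels in a weak
periodic potential (Theorem~\ref{thm:landau}). No symmetry is needed for the
Cantor property; with fourfold symmetry the measure is zero. To our
knowledge, no result valid for all, or even almost all, irrational fluxes
was available for any of these operators.

All three theorems follow from one criterion, Theorem~\ref{thm:crit}. Its
proof starts from the observation that an analytic perturbation of Harper's
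operator is congruent to a Jacobi operator in \emph{each} lattice direction.
A determinant identity compares the two Lyapunov exponents and shows that one
of them vanishes on the spectrum. We then use Kotani's theory~\cite{Ko} for
monotone cocycles, as developed by Avila and Krikorian~\cite{AK2}, the
analytic continuation argument of~\cite{AJ}, and Puig's duality argument.
The idea of running the last step with approximate solutions, so that it
covers all frequencies, is due to~\cite{GJY}. We prove the versions of these
tools that we need. The only deep results quoted without proof are two
theorems of Avila~\cite{Av}, stated in Appendix~\ref{app:proof}.

The paper is organised as follows. Section~\ref{sec:example} presents the
result for the square grid. Sections~\ref{sec:graph} and~\ref{sec:guide}
introduce the graph and the wave guide; the criterion is stated in the
former. The main theorems are stated and proved in Section~\ref{sec:main}.
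The abstract material is collected in three appendices, devoted to the Jacobi
normal form, to monotone cocycles, and to the proof of the criterion.

\section{A motivating example: the square grid}
\label{sec:example}

Let $X_0=(\Z\times\R)\cup(\R\times\Z)$, and let $X_\eps$ be its open
$\eps$-neighbourhood, a plane with square holes. Let $H_\eps$ be the Neumann
Laplacian on $X_\eps$ in a constant magnetic field $B$, and let $H_0$ be the
magnetic Laplacian on $X_0$ with free vertex conditions.

If $\sin k\neq0$, a solution of $H_0f=k^2f$ is determined by its vertex
values $\varphi$, and the vertex conditions read
\[
  (U+U^*+V+V^*)\varphi=4\cos k\;\varphi ,
\]
where $U,V$ are the magnetic shifts on $\ell^2(\Z^2)$. Thus $\sigma(H_0)$
contains a distorted copy of Harper's spectrum between any two consecutive
points $(\pi n)^2$. For $\eps>0$ the transversal modes can still be
eliminated, but the resulting equation couples all pairs of vertices. The
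additional terms are small, yet they are larger than all but finitely many of
the gaps. Nevertheless, we shall prove the following special case of
Theorem~\ref{thm:neu}.

\begin{theorem}
  Let $E_1<\pi^2$ and $B_0>0$. There is $\eps_0>0$ such that for
  $0<\eps<\eps_0$ and every $|B|\le B_0$ with $B/2\pi$ irrational, the set
  $\sigma(H_\eps)\cap[0,E_1]$ has Lebesgue measure zero and contains no
  isolated point of $\sigma(H_\eps)$.
\end{theorem}

Note that $\eps_0$ does not depend on the arithmetic properties of the flux.

\section{Quantum graph model}
\label{sec:graph}

\subsection{Reduction to the vertices}
Forms and inner products are linear in the first argument. Let $\fa$ be a
bounded form on a Hilbert space $\mathcal V$; we call it invertible if the
operator representing it is. Let $\Lambda\colon\mathcal V\to\mathcal G$ be
bounded and onto, and suppose that $\fa$ is invertible on $\ker\Lambda$. For
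$\varphi\in\mathcal G$ there is a unique $u$ with $\Lambda u=\varphi$ and
$\fa(u,\cdot)=0$ on $\ker\Lambda$. The formula
$\langle M\varphi,\Lambda u'\rangle=\fa(u,u')$ defines the \emph{reduction},
or Schur complement, $M$ of $\fa$. The form $\fa$ is invertible iff $M$ is,
in which case $M^{-1}=\Lambda\fa^{-1}\Lambda^*$, and $\Lambda$ maps
$\ker\fa$ bijectively onto $\ker M$.

Let $\Gamma=\ell_1\Z\times\ell_2\Z$. From now on $X_0$ is the union of the
horizontal and vertical lines through $\Gamma$, and the edges parallel to the
$j$-th axis carry the measure $w_j\,\de t$, where $0<w_j\le2$. Write
$x\wedge y=x_1y_2-x_2y_1$, put $A=\frac B2\,x\wedge\de x$, and let $q$ be a
continuous real $\Gamma$-periodic function on $\R^2$. The Hamiltonian $H_0$
is defined by the form
\[
  \int_{X_0}|(\de-\im A)f|^2+q|f|^2
\]
on the space $\mathsf H^1(X_0)$ of continuous functions with $f$ and
$(\de-\im A)f$ in $\mathsf L_2$. Denote by $\sigma_{\mathrm D}$ the union of
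the Dirichlet spectra of $-\de^2/\de t^2+q$ on a horizontal and on a vertical
edge.

The magnetic shift $U$ on $\ell^2(\Gamma)$ is
$(U\varphi)(v)=\exp(-\im\int_v^{v'}A)\,\varphi(v')$ with $v'=v+(\ell_1,0)$,
and $V$ is its vertical analogue. Then
\begin{equation}\label{eq:UV}
  UV=\e^{2\pi\im\alpha}VU,
\end{equation}
where $|\alpha|=|B|\ell_1\ell_2/2\pi$ is the \emph{flux}. For
$z\notin\sigma_{\mathrm D}$, the reduction of the form of $H_0-z$ with
respect to $f\mapsto f|_\Gamma$ is
\begin{equation}\label{eq:h0}
  h_0(z)=a(z)(U+U^*)+b(z)(V+V^*)-e(z).
\end{equation}
Indeed, after $A$ is gauged away, an edge of direction $j$ contributes its
symmetric $2\times2$ Dirichlet-to-Neumann matrix $M_j(z)$. The numbers $a,b$
are the off-diagonal entries of $M_1,M_2$, and $-e=\tr M_1+\tr M_2$.

\begin{lemma}\label{lem:graph}
  At every real point $z_0\notin\sigma_{\mathrm D}$ we have
  \begin{equation}\label{eq:hyp}
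    a(z_0)b(z_0)\neq0,\qquad e'(z_0)>2|a'(z_0)|+2|b'(z_0)|.
  \end{equation}
\end{lemma}
\begin{proof}
  The off-diagonal entry of $M_j$ is $-w_j/y(\ell_j)$, where $y$ solves the
  edge equation with $y(0)=0$, $y'(0)=1$. The matrix $-M_j'$ is the Gram
  matrix of two independent solutions. It is positive definite, so its trace
  exceeds twice the modulus of its off-diagonal entry.
\end{proof}

\subsection{A criterion for Cantor spectrum}
Let $\alpha$ be irrational. The $C^*$-algebra generated by two unitaries
obeying~\eqref{eq:UV} is simple and does not depend on the choice of the
pair. Hence invertibility of its elements can be tested in any
representation. We use in particular the representations $\pi_\theta$,
$\theta\in\T=\R/\Z$, on $\ell^2(\Z)$ given by $(Uf)(n)=f(n+1)$ and
$(Vf)(n)=\e^{2\pi\im(\theta+n\alpha)}f(n)$. A gauge transformation and a
partial Fourier transformation identify the representation on
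$\ell^2(\Gamma)$ with $\int_\T^\oplus\pi_\theta\,\de\theta$.

For $R\geq1$ let $\Alg_R$ be the Banach algebra of series
$x=\sum x_{mn}U^mV^n$ with norm $\|x\|_R=\sum|x_{mn}|R^{|m|+|n|}$. Let $\Fou$
be the automorphism with $\Fou U=V$, $\Fou V=U^{-1}$.

\begin{theorem}\label{thm:crit}
  Let $a,b,e$ be holomorphic in a disc $\mathcal D$ centred at $z_0\in\R$,
  real on the real axis, and subject to~\eqref{eq:hyp}. Define $h_0$
  by~\eqref{eq:h0}. There are $R>1$, $\delta>0$ and an open interval
  $I\ni z_0$, independent of $\alpha$, with the following property. Let
  $\alpha$ be irrational, and let $h\colon\mathcal D\to\Alg_R$ be
  holomorphic with
  \[
    h(\bar z)=h(z)^*,\qquad \sup_{\mathcal D}\|h-h_0\|_R\le\delta .
  \]
  Put $\Sigma=\{E\in I: h(E)\text{ is not invertible}\}$. Then
  \begin{enumerate}
  \item[(i)] $\Sigma$ is nowhere dense;
  \item[(ii)] for each $E\in I$, $\pi_\theta(h(E))$ is injective for almost
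    every $\theta$;
  \item[(iii)] if $a=b$ and $\Fou h=h$, then $\Sigma$ has measure zero.
  \end{enumerate}
\end{theorem}

The proof occupies the appendices. By compactness, the theorem shows in
particular that for $\lambda\ne0$ and suitable $R$, all self-adjoint elements
of an $\Alg_R$-neighbourhood of $U+U^*+\lambda(V+V^*)$ have Cantor spectrum.

\begin{definition}
  A self-adjoint operator $H$ \emph{has Cantor spectrum in} $K\subset\R$ if
  $\sigma(H)\cap K$ is nowhere dense and $H$ has no eigenvalue in $K$. In
  particular, no point of $K$ is then an isolated point of $\sigma(H)$.
\end{definition}

\section{Quantum wave guide model}
\label{sec:guide}

Let $Q\subset(-1,1)^2$ be a Lipschitz domain whose boundary contains the four
segments $\{\pm1\}\times(-w_1/2,w_1/2)$ and $(-w_2/2,w_2/2)\times\{\pm1\}$,
called \emph{mouths}. The network $X_\eps$ consists of the junctions
$v+\eps Q$, $v\in\Gamma$, joined through their mouths by straight rectangles
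of length $\ell_j-2\eps$ and width $\eps w_j$. Section~\ref{sec:example}
corresponds to $Q=(-1,1)^2$ and $w_j=2$. Let $H_\eps$ and
$H_\eps^{\mathrm D}$ be the Neumann and Dirichlet operators defined by the
form
\[
  \int_{X_\eps}|(\de-\im A)u|^2+q|u|^2 .
\]
The model is called \emph{symmetric} if $\ell_1=\ell_2$, $w_1=w_2$, and $Q$
and $q$ are invariant under the rotation by $\pi/2$.

Let $s_j\colon\R\to\R$ be the continuous function which equals $n\ell_j$ on
$[n\ell_j-\eps,n\ell_j+\eps]$ and is affine between these intervals. Then
$p(x)=(s_1(x_1),s_2(x_2))$ maps $X_\eps$ onto $X_0$, collapsing each junction
to its vertex. The function $x-p(x)$ is periodic and of size $O(\eps)$. A
direct calculation gives
\[
  A=p^*A+A'+\de\bigl(\tfrac B2\,p\wedge(x-p)\bigr),\qquad
  A'=\tfrac B2\,(x-p)\wedge(\de x+\de p).
\]
We gauge away the exact term and work with $p^*A+A'$. The form $A'$ is
periodic and $|A'|\le C|B|\eps$. The form $p^*A$ vanishes on the junctions,
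and on each rectangle it is the pull-back of an exact form on the edge. In
the symmetric case both are invariant under the rotation.

\section{Closeness of the reduced operators and main results}
\label{sec:main}

Throughout, $|B|\le B_0$ with $B_0$ fixed, and all estimates are uniform in
$B$.

\subsection{Neumann networks}
We normalise integrals over $X_\eps$ by the factor $1/\eps$. Put
$D=\de-\im p^*A$ and $\|u\|_1^2=\|Du\|^2+\|u\|^2$, and use the analogous norm
on $X_0$. Let $(\Lambda u)(v)$ be the mean of $u$ over $v+\eps Q$.

\begin{proposition}\label{prp:close}
  Let $\mathcal D$ be a disc centred on $\R$ whose closure is disjoint from
  $\sigma_{\mathrm D}$, and let $R>1$. For small $\eps$, the reduction
  $h_\eps(z)$ of the form of $H_\eps-z$ with respect to $\Lambda$ exists for
  $z\in\mathcal D$. It is a holomorphic $\Alg_R$-valued function with
  $h_\eps(\bar z)=h_\eps(z)^*$, and
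  $\sup_{\mathcal D}\|h_\eps-h_0\|_R\to0$ as $\eps\to0$. In the symmetric
  case $\Fou h_\eps=h_\eps$.
\end{proposition}

\begin{proof}
  We use identification maps of the kind employed in~\cite{KZ,EP}. Put
  $\mathcal Jf=f\circ p$. Let $Nu$ be the transversal mean of $u$ on the
  rectangles, regarded through $p$ as a function on the edges. The trace and
  Poincar\'e inequalities on $Q$ give, after scaling,
  \[
    \sum_{v}\sum_{\text{edges at }v}|Nu(v)-\Lambda u(v)|^2
    \le C\eps\|Du\|^2 .
  \]
  On each edge, add to $Nu$ the function which is affine in the gauge $A=0$
  and corrects the end values to $\Lambda u$. This defines
  $\Pi u\in\mathsf H^1(X_0)$ with $\Pi u|_\Gamma=\Lambda u$. The maps $\Pi$
  and $\mathcal J$ are uniformly bounded for the norms $\|\cdot\|_1$, and
  $\Pi\mathcal J=1$. Together with the Poincar\'e inequality on the
  junctions and cross-sections, the last estimate yields
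  \begin{equation}\label{eq:w}
    \|w\|+\|Nw\|_1\le C\eps^{1/2}\|w\|_1,\qquad w\in\ker\Pi,
  \end{equation}
  where the norm of $Nw$ is taken edge by edge.

  For $\xi\in\C^2$ consider the form
  \[
    \fa_\eps^\xi(u,u')=\bigl\langle(D-\im A'+\xi\cdot\de p)u,\,
      (D-\im A'-\bar\xi\cdot\de p)u'\bigr\rangle+\langle(q-z)u,u'\rangle,
  \]
  and let $\fa_0^\xi$ be its analogue on $X_0$, without $A'$ and with $x$ in
  place of $p$. Write $u=\mathcal Jf+w$ and $u'=\mathcal Jf'+w'$ with
  $w,w'\in\ker\Pi$. Uniformly for $z\in\mathcal D$ and bounded $\xi$,
  \begin{equation}\label{eq:block}
    \fa_\eps^\xi(u,u')=\fa_0^\xi(f,f')+\langle w,w'\rangle_1
      +o(1)\|u\|_1\|u'\|_1 .
  \end{equation}
  To see this, note that $A'$ and $q-q\circ p$ tend to zero uniformly, that
  $p$ stretches the rectangles by $1+O(\eps)$, and that the junctions have
  normalised area $O(\eps)$. Terms containing an undifferentiated $w$ or
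  $w'$ are small by~\eqref{eq:w}. In the remaining mixed terms, $Dw$ or
  $Dw'$ is paired with a longitudinal, transversally constant form supported
  on the rectangles. These terms involve only $Nw$ or $Nw'$ and are again
  small by~\eqref{eq:w}.

  We have $u\in\ker\Lambda$ iff $f$ vanishes on $\Gamma$. On such $f$ the
  form $\fa_0^\xi$ splits into Dirichlet problems on the edges, and $\xi$ is
  removed by multiplying with an exponential on each edge. So it is
  invertible there, with a uniform bound. By~\eqref{eq:block}, the reduction
  $h_\eps^\xi(z)$ of $\fa_\eps^\xi$ exists for small $\eps$ and for $\xi$ in
  a prescribed polydisc. It is holomorphic in $(z,\xi)$ and converges
  uniformly in operator norm to the reduction $h_0^\xi(z)$ of $\fa_0^\xi$.

  For imaginary $\xi$, the form $\fa_\eps^\xi$ arises from $\fa_\eps^0$ by
  the unitary multiplication with $\e^{\xi\cdot p}$. Since $p$ is constant
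  on the junctions, the matrix elements satisfy
  $h_\eps^\xi(v,v')=\e^{\xi\cdot(v'-v)}h_\eps(v,v')$. By analyticity this
  holds in the whole polydisc, and likewise for $h_0$. The operator $h_\eps$
  commutes with the magnetic translations of $\ell^2(\Gamma)$, so it is a
  series in $U,V$. Taking $\xi_j=\pm\ell_j^{-1}\log(2R)$, we get
  \[
    |(h_\eps-h_0)_{mn}|\le o(1)\,(2R)^{-|m|-|n|},
  \]
  which proves the convergence in $\Alg_R$. The relation
  $h_\eps(\bar z)=h_\eps(z)^*$ is inherited from the form. In the symmetric
  case $h_\eps$ commutes with the rotation of $\Gamma$, which implements
  $\Fou$ or its inverse.
\end{proof}

\begin{theorem}\label{thm:neu}
  Let $K\subset\R\setminus\sigma_{\mathrm D}$ be compact. There is
  $\eps_0>0$ such that for $0<\eps<\eps_0$ and every $|B|\le B_0$ with
  irrational flux, $H_\eps$ has Cantor spectrum in $K$. In the symmetric
  case $\sigma(H_\eps)\cap K$ has measure zero. Moreover, every point of
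  $\sigma(H_0)\cap K$ is a limit of points of $\sigma(H_\eps)$ as
  $\eps\to0$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:graph}, Theorem~\ref{thm:crit} applies at each
  $z_0\in K$. Cover $K$ by finitely many of the intervals $I$. By
  Proposition~\ref{prp:close}, $h_\eps$ meets the hypotheses on all of them
  for small $\eps$. A point $E\in K$ lies in $\sigma(H_\eps)$ iff
  $h_\eps(E)$ is not invertible, and it is an eigenvalue iff $h_\eps(E)$ has
  a kernel in $\ell^2(\Gamma)$. The first two claims follow. If
  $E\in\sigma(H_0)\cap K$, then $h_\eps(E)$ converges to a non-invertible
  operator. Since $\|h_\eps(E)^{-1}\|\le
  C(1+\operatorname{dist}(E,\sigma(H_\eps))^{-1})$, the distance tends to
  zero.
\end{proof}

\subsection{Dirichlet networks}
Let $\ell_1=\ell_2=1$ and $w_1=w_2=w$. Denote by $Q_\infty$ the junction $Q$
with four half-strips attached to its mouths. We assume that the bottom $E_*$
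of the spectrum of its Dirichlet Laplacian satisfies $E_*<\pi^2/w^2$. It is
then a simple isolated eigenvalue with a positive normalised eigenfunction
$\psi$. The assumption holds for the ordinary cross~\cite{SRW}, which
properly contains the square $|x_1|+|x_2|<w$ with first eigenvalue
$\pi^2/w^2$.

\begin{theorem}\label{thm:dir}
  There are $\eta,\eps_0>0$ such that for $0<\eps<\eps_0$ and every
  $|B|\le B_0$ with irrational flux, the part of
  $\sigma(H_\eps^{\mathrm D})$ below $(E_*+\eta)/\eps^2$ is a non-empty
  Cantor set. In the symmetric case it has measure zero.
\end{theorem}

\begin{proof}
  Dilate the network by $1/\eps$ and multiply energies by $\eps^2$. The
  rectangles become $(0,N)\times(-w/2,w/2)$ with $N=1/\eps-2$. We gauge away
  $p^*A$ on each of them. The potentials $A'$ and $q$ contribute a form
  $\fp$ with
  \[
    |\fp(u,u')|\le C\eps^2\int(|u|+|\nabla u|)(|u'|+|\nabla u'|).
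  \]
  In particular there is no spectrum below $-1$. Let $\eta$ be small and let
  $z$ lie in a small complex neighbourhood of $[-1,E_*+\eta]$.

  \emph{Elimination of the rectangles.} Let $\mathcal H$ be the space of
  restrictions to $Q$ of functions in $\mathsf H_0^1(Q_\infty)$. The
  Dirichlet problems on the rectangles are uniformly coercive. Reduction to
  the junctions therefore gives a form on $\mathcal H\otimes\ell^2(\Gamma)$,
  \[
    D(z)\otimes1+\sum_{W}C_W(z)\otimes W,\qquad W\in\{U^{\pm1},V^{\pm1}\}.
  \]
  Put $\kappa_n(z)=(n^2\pi^2/w^2-z)^{1/2}$ and $\kappa=\kappa_1(E_*)$. If
  $\fp$ is omitted, the $n$-th transversal mode of a rectangle contributes
  $\kappa_n\coth\kappa_nN$ to $D$ and $-\kappa_n/\sinh\kappa_nN$ to the
  coupling of its ends; call the resulting coupling $C_W^0$. Restoring
  $\fp$, we obtain $D=D_\infty+O(\eps^2)$, where $D_\infty(z)$ is the
  reduction to $Q$ of the form of $-\Delta-z$ on $Q_\infty$. We claim that
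  \begin{equation}\label{eq:hop}
    C_W=O(\e^{-cN}),\qquad
    C_W=C_W^0+O(\eps\e^{-\kappa N})\quad\text{if }|z-E_*|\le\kappa\eps .
  \end{equation}

  Let $u$ solve the unperturbed equation on a rectangle, with data of norm
  at most one at $x=0$ and zero data at $x=N$. Let $u'$ be a corresponding
  solution for $\bar z$ with the ends interchanged. The change of the
  coupling is $\fp(u,u')-\fp(\mathcal G\fp u,u')$, where $\mathcal G$ solves
  the perturbed Dirichlet problem. Suppose $|z-E_*|\le\kappa\eps$ and put
  $\kappa_*=\kappa-\eps$. Then $\pi^2/w^2-\Re z-\kappa_*^2\ge\kappa\eps/2$.
  Hence the perturbed form conjugated by $\e^{\kappa_*x}$ has real part at
  least $c\eps\|\cdot\|^2_{\mathsf H^1}$, and the conjugated $\mathcal G$ has
  norm $O(1/\eps)$. Separation of variables gives
  \[
    \|\e^{\kappa_*x}u\|_{\mathsf H^1}\le C\eps^{-1/2},\qquad
    \|\e^{-\kappa_*x}u'\|_{\mathsf H^1}\le C\eps^{-1/2}\e^{-\kappa N}.
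  \]
  The two terms are thus $O(\eps\e^{-\kappa N})$ and
  $O(\eps^2\e^{-\kappa N})$. The same argument with a small fixed $\kappa_*$
  proves the first bound in~\eqref{eq:hop}.

  \emph{Reduction to the ground state.} The form $D_\infty(E_*)$ is
  non-negative, coercive up to a compact term, and has kernel $\C\psi$. So
  for small $\eta$ the form $D_\infty(z)$ is coercive on the kernel of
  $u\mapsto\int_Qu\psi/\int_Q\psi^2$. Reduce with respect to this functional
  at every vertex. By~\eqref{eq:hop}, the Neumann series in the couplings
  converges in the analogue of $\Alg_R$ with operator coefficients, for any
  fixed $R$. It gives, in $\Alg_R$,
  \[
    h(z)=f(z)+\sum_WC_W(z)(\psi_z,\psi_{\bar z})\,W+O(\max_W\|C_W\|^2).
  \]
  Here $f$ is the scalar reduction of $D$, and
  $\psi_z=\psi+O(|z-E_*|+\eps^2)$ is the solution defining it. For real $z$,
  $-f'(z)$ is the squared $\mathsf L_2$-norm of the extension of $\psi_z$,
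  so $f'\le-c$. The reduction $f_\infty$ of $D_\infty$ satisfies
  $f_\infty(E_*)=0$ and $f_\infty'(E_*)=-1$. Hence $f$ has a real zero
  $E_\eps=E_*+O(\eps^2)$, and $f'(E_\eps)\to-1$.

  Using the two bounds in~\eqref{eq:hop} in turn, we see that the spectrum
  below $E_*+\eta$ lies within $C\e^{-\kappa N}$ of $E_\eps$. Uniformly for
  bounded $\zeta\in\C$ we have, in $\Alg_R$,
  \[
    \e^{\kappa N}h(E_\eps+\e^{-\kappa N}\zeta)\longrightarrow
    -t_1(U+U^*)-t_2(V+V^*)-\zeta .
  \]
  Here $t_j$ is $2\kappa$ times the product of the first transversal
  coefficients of $\psi$ at the two mouths of direction $j$, so $t_j>0$. The
  limit satisfies~\eqref{eq:hyp} everywhere, and Theorem~\ref{thm:crit}
  applies as before. In the symmetric case $\psi$ is rotation invariant, so
  $t_1=t_2$ and $\Fou h=h$. The spectrum is non-empty because $h$ passes from
  positive to negative definite as $\zeta$ increases.
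\end{proof}

\subsection{Landau levels}
The criterion also covers the weak-potential regime considered
in~\cite{TKNN}. Let $L_n$ be the Laguerre polynomial of degree $n$, and let
$q^0(x)=2\cos2\pi x_1+2\lambda\cos2\pi x_2$ with real $\lambda\neq0$.

\begin{theorem}\label{thm:landau}
  Let $B>0$ with $B/2\pi$ irrational, and suppose $L_n(2\pi^2/B)\ne0$, which
  always holds for $n=0$. There are $R,\delta,\mu_0>0$ with the following
  property. If $0<\mu<\mu_0$ and $q$ is real and $\Z^2$-periodic with
  $\sum_k|\hat q_k-\hat q^0_k|R^{|k_1|+|k_2|}\le\delta$, then the part of the
  spectrum of $(-\im\nabla-A)^2+\mu q$ on $\mathsf L_2(\R^2)$ within
  distance $B$ of $(2n+1)B$ is a Cantor set. It has measure zero if
  $\lambda=1$ and $q$ is invariant under the rotation by $\pi/2$.
\end{theorem}

\begin{proof}
  Write $x=Y+Z$ with the cyclotron coordinates $Y$ and the guiding centre
  $Z$. They act on the two factors of
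  $\mathsf L_2(\R^2)\cong\mathsf L_2(\R)\otimes\mathsf L_2(\R)$. The Landau
  Hamiltonian acts on the first factor, with simple eigenvalues $(2j+1)B$.
  The operators $U=\e^{2\pi\im Z_1}$ and $V=\e^{2\pi\im Z_2}$
  satisfy~\eqref{eq:UV} with $|\alpha|=2\pi/B$, and they form the direct
  integral of the $\pi_\theta$ over $0\le\theta<|\alpha|$.

  The potential $q=\sum\hat q_k\,\e^{2\pi\im k\cdot Y}\otimes
  \e^{2\pi\im k\cdot Z}$ lies in the analogue of $\Alg_R$ with operator
  coefficients. Reduce to the $n$-th level at the energy $(2n+1)B+\mu z$,
  with $z$ bounded, and divide by $\mu$. The Neumann series converges in that
  algebra for small $\mu$. The $n$-th diagonal element of
  $\e^{2\pi\im Y_j}$ is $g=\e^{-\pi^2/B}L_n(2\pi^2/B)\neq0$, so the result is
  \[
    g\bigl(U+U^*+\lambda(V+V^*)\bigr)-z+O(\delta)+O(\mu)
    \quad\text{in }\Alg_R .
  \]
  The spectrum in question is non-empty and corresponds to
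  $|z|\le\|q\|_\infty$. The rotation preserves the level and implements
  $\Fou^{\pm1}$ on the second factor. Now apply Theorem~\ref{thm:crit}.
\end{proof}

\begin{remark}
  We make no claim near $\sigma_{\mathrm D}$, where the infinitely degenerate
  eigenvalues of the graph lie, nor at energies growing as $\eps\to0$ in the
  Neumann case. We also do not claim that all gaps allowed by gap labelling
  are open.
\end{remark}

\appendix

\section{Jacobi normal form}
\label{app:jacobi}

We work under the hypotheses of Theorem~\ref{thm:crit}. Shrink $\mathcal D$
so that $a^{\pm1},b^{\pm1},e$ are bounded on it. We choose, in this order, a
large $r_0$, the number $R'=4r_0$, a large $R$, a small interval $I$ and a
small $\delta$. The choices are made to work also with $a$ and $b$
interchanged, and they do not involve $\alpha$.

For a holomorphic family put $x^\sharp(z)=x(\bar z)^*$. Series in $V$ are
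identified with functions of $\theta$ through $V=\e^{2\pi\im\theta}$, so that
$Uf(\theta)=f(\theta+\alpha)U$.

\begin{lemma}\label{lem:jacobi}
  Use the norm with weight $R^{|m|}R'^{|n|}$. There is a holomorphic family
  $G=1+g$, where $g=O(\delta)$ contains only positive powers of $U$, such
  that
  \[
    J:=G^\sharp hG=c(\theta)U+U^*c^\sharp(\theta)+d(\theta),
  \]
  with $c=a+O(\delta)$ and $d=d^\sharp=2b\cos2\pi\theta-e+O(\delta)$.
\end{lemma}

\begin{proof}
  Let $\mathsf P$ delete the terms with $m\le1$. The map $g\mapsto aUg$ sends
  the series with $m\geq1$ onto those with $m\ge2$ and multiplies norms by
  $|a|R$. It differs from $g\mapsto\mathsf P(hg)$ by a map of norm at most
  $|a|/R+2|b|R'+|e|+\delta$. For large $R$ the latter map is therefore
  invertible. The equation $\mathsf P(hg)=-\mathsf Ph$ has a holomorphic
  solution $g=O(\delta)$. Now $hG$ contains only powers $m\le1$, and so does
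  $J=G^\sharp(hG)$. Since $J^\sharp=J$, only $|m|\le1$ occur. Finally,
  $J=h_0+O(\delta)$.
\end{proof}

Write $c=c_0\e^{\im\vartheta}$ and $c^\sharp=c_0\e^{-\im\vartheta}$ with
$c_0=a+O(\delta)$ and $\vartheta=O(\delta)$. Both $c_0$ and $\vartheta$ are
real for real $(z,\theta)$. For real $z$, the operator $\pi_\theta(J)$ is
gauge equivalent to the Jacobi matrix of the recursion
\begin{equation}\label{eq:rec}
  c_0(\theta)u(\theta+\alpha)+c_0(\theta-\alpha)u(\theta-\alpha)
  +d(\theta)u(\theta)=0
\end{equation}
along the orbit of $\theta$. Put $s=-\sigma z$ with
$\sigma=e'(z_0)/2-|b'(z_0)|$. In the variables
$\bigl(u(\theta),\,c_0(\theta-\alpha)u(\theta-\alpha)+su(\theta)\bigr)$, the
transfer matrix of~\eqref{eq:rec} is
\[
  T(z,\theta)=\begin{pmatrix}1&0\\ s&1\end{pmatrix}
  \begin{pmatrix}(s-d)/c_0&-1/c_0\\ c_0&0\end{pmatrix}\in\mathrm{SL}(2,\C).
\]
It is holomorphic for $2\pi|\Im\theta|<\log R'$. Let
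$\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:mono}
  The symmetric matrix $P=\Omega T^{-1}\partial_zT$ is positive definite on
  $I\times\T$.
\end{lemma}
\begin{proof}
  Let $u$ and $u_+$ be the first components of $v\in\R^2$ and $Tv$; they
  determine $v$. Differentiation gives
  \[
    v^{\mathsf T}Pv=(Tv)^{\mathsf T}\Omega\,(\partial_zT)v
    =\sigma u_+^2-2(\partial_zc_0)uu_+-(\partial_zd+\sigma)u^2 .
  \]
  At $z_0$, up to errors $O(\delta)$, we have $\partial_zc_0=a'$ and
  $-\partial_zd-\sigma\ge\sigma$. Since $\sigma>|a'(z_0)|$
  by~\eqref{eq:hyp}, the claim follows for small $I$ and $\delta$.
\end{proof}

Put $T_n(z,\theta)=T(z,\theta+(n-1)\alpha)\cdots T(z,\theta)$, and define the
Lyapunov exponent
\[
  L(z,y)=\inf_n\frac1n\int_\T\log\|T_n(z,\theta+\im y)\|\,\de\theta,
  \qquad L(z)=L(z,0).
\]
It is subharmonic in $z$, convex in $y$, and even in $y$ for real $z$.

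We compute it for large $y$. Let $r_0\le r\le2r_0$. For
$W=U^{\pm1}$ consider the Banach algebra of series with the one-sided weight
$r^{\pm m}$, and put $k_W=a$. For $W=V^{\pm1}$ use the weight $r^{\pm n}$, and
put $k_W=b$. In this algebra $k_W^{-1}W^{-1}h=1+O(1/r)$, and
$\tr x=x_{00}$ is a bounded trace. Define
\[
  \tau_W(z)=\log|k_W|+\Re\tr\log\bigl(k_W^{-1}W^{-1}h(z)\bigr),\qquad
  \gamma=\tau_{V^{-1}}-\tfrac12(\tau_U+\tau_{U^{-1}}).
\]
The logarithm is given by its power series, so these continuous functions do
not depend on $r$. The next formula replaces the Aubry--Andr\'e relation
between dual Lyapunov exponents.

\begin{lemma}\label{lem:det}
  If $r_0\le\e^{2\pi y}\le2r_0$, then $L(z,y)=2\pi y+\gamma(z)$ for
  $z\in\mathcal D$. On the real axis, replacing $h$ by $\Fou^{-1}h$ changes
  the sign of $\gamma$. If $a=b$ and $\Fou h=h$, then $\gamma=0$ on
  $\mathcal D$.
\end{lemma}

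\begin{proof}
  Near the identity, $\tr\log$ is additive on products, as one sees by
  differentiating along a path. It vanishes on $1+x$ if $x$ contains only
  positive, or only negative, powers of $U$. Hence $h$ may be replaced by
  $J$ in the definition of $\tau_W$.

  The series $U^{-1}J$ equals $c(\theta-\alpha)$ plus negative powers of
  $U$. Thus $\tau_U=\int\log|c|$, and similarly
  $\tau_{U^{-1}}=\int\log|c^\sharp|$. Since $c_0/a$ is close to one in the
  strip, Cauchy's theorem gives
  \[
    \tfrac12(\tau_U+\tau_{U^{-1}})
    =\int_\T\log|c_0(\theta+\im y)|\,\de\theta .
  \]
  Now use the weight $r^{-n}$ with $r=\e^{2\pi y}$. The equation
  \[
    \beta(\theta)=d(\theta)-c_0(\theta-\alpha)^2/\beta(\theta-\alpha)
  \]
  has a solution $\beta=bV^{-1}(1+O(1/r))$ by the contraction principle. It
  yields
  \[
    J=(1+U^*c^\sharp\beta^{-1})\,\beta\,(1+\beta^{-1}cU),
  \]
  where the outer factors are $1+O(1/r)$. Consequently
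  $\tau_{V^{-1}}=\int\log|\beta(\theta+\im y)|\,\de\theta-2\pi y$. On the
  other hand, the relation
  $c_0(\theta)u(\theta+\alpha)=-\beta(\theta)u(\theta)$ defines solutions
  of~\eqref{eq:rec} on $\Im\theta=y$. They span a continuous invariant line
  with exponent $\int\log|\beta/c_0|>0$, which must equal $L(z,y)$. This
  proves the formula.

  For real $z$, taking adjoints gives $\tau_W=\tau_{W^{-1}}$. The
  automorphism $\Fou$ preserves the trace and permutes the four elements $W$
  and their algebras cyclically. The remaining claims follow.
\end{proof}

\section{Monotone cocycles}
\label{app:kotani}

Here we use only that $T$ is holomorphic near $I\times\T$, real on it, and
satisfies Lemma~\ref{lem:mono}. Lemma~\ref{lem:kotani} is a form of Kotani's
theory, cf.~\cite{Ko,AK2}.

An \emph{invariant field} at $E\in I$ is an integrable function $S$ on $\T$,
with values in the real positive definite matrices of determinant one, such
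that $T(E,\theta)S(\theta)T(E,\theta)^{\mathsf T}=S(\theta+\alpha)$ almost
everywhere.

\begin{lemma}\label{lem:deriv}
  Let $S$ be an invariant field at $E$, let $\xi,\eta\in\R$, and put
  $X=T^{-1}(\xi\partial_z+\eta\partial_\theta)T$ at $z=E$. Then
  \[
    \limsup_{t\downarrow0}\frac{L(E+\im\xi t,\eta t)}t
    \le\frac12\Bigl|\int_\T\tr(\Omega XS)\,\de\theta\Bigr| .
  \]
\end{lemma}

\begin{proof}
  The matrix $O(\theta)=S(\theta+\alpha)^{-1/2}T(E,\theta)S(\theta)^{1/2}$ is
  a rotation. Conjugating the perturbed cocycle in the same way does not
  change its exponent, because $\log\|S\|$ is integrable. The result is
  \[
    O(\theta)\bigl(1+\im tY(\theta)+\text{error}\bigr),\qquad
    Y=S^{-1/2}XS^{1/2},
  \]
  with an error of norm at most $Ct^2\|S(\theta)\|$. The antisymmetric part
  of the real matrix $Y$ is $-\frac12\nu\Omega$, where
  $\nu=\tr(\Omega XS)$, and it commutes with rotations. The symmetric part
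  contributes an anti-Hermitian term to $\im Y$, which does not affect norms
  to first order. Hence, for fixed $n$ and $\theta$, the logarithm of the
  norm of the $n$-fold product is
  \[
    \frac t2\Bigl|\sum_{k<n}\nu(\theta+k\alpha)\Bigr|+o(t).
  \]
  It also lies between $0$ and $Ct\sum_{k<n}\|S(\theta+k\alpha)\|$. By
  subadditivity and dominated convergence, the upper limit in the lemma is at
  most $\frac12\int|\frac1n\sum_{k<n}\nu(\theta+k\alpha)|\,\de\theta$. Let
  $n\to\infty$ and use the $\mathsf L_1$ ergodic theorem.
\end{proof}

Let $\UHP$ be the upper half-plane, on which matrices act by M\"obius
transformations. Put $[v]=\Im(v_1\bar v_2)$ for $v\in\C^2$. Real matrices of
determinant one preserve $[\,\cdot\,]$. Taylor's formula and the positivity
of $P$ give, locally uniformly in $E\in I$,
\begin{equation}\label{eq:cone}
  [T(E+\im t,\theta)v]=[v]+t\,(1+O(t))\,v^*P(E,\theta)v .
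\end{equation}
For small $t>0$, therefore, $T$ maps the closure of $\UHP$ in the Riemann
sphere into a compact subset of $\UHP$. For small $t<0$ the same holds for
$T^{-1}$. By the Schwarz lemma there is in both cases an invariant section
$m(z,\theta)\in\UHP$. It is jointly holomorphic near every point with
$\Im z\neq0$ and $\theta\in\T$, since the contraction persists there. With
$v=(m,1)^{\mathsf T}$ write
\begin{equation}\label{eq:mu}
  T(z,\theta)v(z,\theta)=\mu(z,\theta)\,v(z,\theta+\alpha).
\end{equation}
Then $2\int\log|\mu|=\int\log([Tv]/[v])$, and by~\eqref{eq:cone} this has the
sign of $t$. Thus $L=\pm\int\log|\mu|$ for $\pm\Im z>0$. In particular $L$ is
positive and harmonic off the real axis.

\begin{lemma}\label{lem:kotani}
  For almost every $E\in I$ with $L(E)=0$ there is an invariant field at
  $E$, and $m(E+\im0,\theta)=m(E-\im0,\theta)\in\UHP$ for almost every
  $\theta$.
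\end{lemma}

\begin{proof}
  Locally, $L$ is the sum of a harmonic function and the logarithmic
  potential of a measure on $\R$. At every $E$ where the maximal function of
  this measure is finite, $L(E+\im t)-L(E)=O(|t|)$. So for almost every zero
  $E$ of $L$,
  \[
    l:=\liminf_{t\downarrow0}L(E+\im t)/t<\infty .
  \]
  Note that $L(E-\im t)=L(E+\im t)$. By the theorems of Fatou and Fubini we
  may also assume that $m_\pm=m(E\pm\im0,\theta)$ exist in the closure of
  $\UHP$ for almost every $\theta$. From~\eqref{eq:cone}, for both signs of
  $t$,
  \[
    2L(E+\im t)\ge\int_\T\log\Bigl(1+|t|(1-C|t|)\frac{v^*Pv}{\Im m}\Bigr)
    \de\theta ;
  \]
  for $t<0$ we use $-\log(1-x)\ge\log(1+x)$. The quotient tends to infinity
  as $m$ approaches $\partial\UHP$. Fatou's lemma shows that $m_\pm\in\UHP$
  almost everywhere and that $S_\pm=\Re(v_\pm v_\pm^*)/\Im m_\pm$ satisfy
  $\frac12\int\tr(PS_\pm)\le l$. These matrices have determinant one and are
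  invariant fields.

  The normalised sum $S=(S_++S_-)/\sqrt{\det(S_++S_-)}$ is an invariant field
  too. We have $\det(S_++S_-)\ge4$, with equality only where $S_+=S_-$. If
  $m_+\neq m_-$ on a set of positive measure, then
  $\frac12\int\tr(PS)<l$. This contradicts Lemma~\ref{lem:deriv} with
  $\xi=1$, $\eta=0$.
\end{proof}

\begin{lemma}\label{lem:analytic}
  If $L=0$ on an open interval $I'\subset I$, then $m$ extends to a
  holomorphic $\UHP$-valued function on a neighbourhood of $I'\times\T$.
\end{lemma}

\begin{proof}
  We argue as in~\cite{AJ}. Put $\omega=(m-\im)/(m+\im)$, and take a small
  disc centred on $I'$. For almost every $\theta$, the boundary values of the
  bounded function $\omega(\cdot,\theta)$ from the two half-discs agree almost
  everywhere. It therefore extends holomorphically to the disc. By Montel's
  theorem and continuity off the axis, the extension exists for all $\theta$
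  and is jointly continuous. The maximum principle gives $|\omega|<1$.

  The Fourier coefficients $\hat\omega_k(z)$ are holomorphic and bounded by
  one. On a fixed small disc off the axis they are $O(\e^{-c|k|})$. By the
  two-constants theorem they decay exponentially, uniformly on each compact
  part of the original disc. This proves joint analyticity.
\end{proof}

\section{Proof of the criterion}
\label{app:proof}

We quote two results of Avila~\cite[Theorems~5 and~6]{Av}. Consider an
analytic $\mathrm{SL}(2,\C)$-cocycle over an irrational rotation, and let
$L(y)$ be its Lyapunov exponent on $\Im\theta=y$. First, the right derivative
of $L(y)$ always lies in $2\pi\Z$. Second, if $L(0)>0$ and $L(y)$ is affine
near $0$, then the cocycle is uniformly hyperbolic.

\begin{lemma}\label{lem:zero}
  If $E\in\Sigma$ and $\gamma(E)\le0$, then $L(E)=0$.
\end{lemma}

\begin{proof}
  The function $L(E,\cdot)$ is even and convex, and by Lemma~\ref{lem:det}
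  it has slope $2\pi$ on an interval of positive $y$. So its right derivative
  at zero is $0$ or $2\pi$. In the second case the slope is $2\pi$ all the
  way, and $L(E)=\gamma(E)\le0$. In the first case $L(E,\cdot)$ is constant
  near zero, because its slopes are quantised. If $L(E)$ were positive, the
  cocycle would be uniformly hyperbolic. Its stable and unstable solutions
  would then provide a Green function for $\pi_\theta(J)$ with uniform
  exponential decay. Thus $J(E)$, and with it $h(E)$, would be invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(iii)]
  Here $\gamma=0$, so $L=0$ on $\Sigma$ by Lemma~\ref{lem:zero}. Convexity
  and Lemma~\ref{lem:det} give
  \begin{equation}\label{eq:lower}
    L(z,y)\ge2\pi y\qquad\text{for all $z\in\mathcal D$ and small $y\ge0$}.
  \end{equation}
  If $\Sigma$ had positive measure, Lemma~\ref{lem:kotani} would provide an
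  invariant field $S$ at some $E$. Since $\int\tr(PS)>0$, we can choose $\xi$
  so that the integral in Lemma~\ref{lem:deriv} vanishes for $\eta=1$. Then
  $L(E+\im\xi t,t)=o(t)$, contrary to~\eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(ii)]
  As $G$ is invertible, it suffices to consider $J$. The projection
  $\mathsf p_\theta$ onto $\ker\pi_\theta(J)$ has rank at most one. By
  covariance, $\int\mathsf p_\theta(n,n)\,\de\theta$ does not depend on $n$.
  Its sum over $n\in\Z$ is at most one, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}(i)]
  The set $\Sigma$ is closed in $I$. Suppose that it contains an open interval
  $I'$. Passing to a subinterval, and replacing $h$ by $\Fou^{-1}h$ if
  necessary, we may assume $\gamma\le0$ on $I'$. Then $L=0$ on $I'$, and
  Lemma~\ref{lem:analytic} applies.

  \emph{Step 1: a resonant energy.} Equation~\eqref{eq:mu} extends to a
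  neighbourhood of $I'\times\T$. Its second component reads
  $\mu=c_0m(\theta)/(1-sm(\theta+\alpha))$. For real $z$ we have
  $m\in\UHP$ and $s,c_0\in\R$, so $\mu$ has winding number zero in $\theta$.
  Hence $\rho(z)=-\im\int\log\mu\,\de\theta$ is holomorphic near $I'$. It is
  real on $I'$, and it is not constant, because $-\Im\rho=L>0$ for
  $\Im z>0$. Fix $E\in I'$ with
  \[
    2\rho(E)\in2\pi(\Z+\alpha\Z).
  \]
  At this energy $\tilde v=v/\sqrt{\Im m}$ satisfies
  $T\tilde v(\theta)=\e^{\im\phi(\theta)}\tilde v(\theta+\alpha)$, where
  $\phi$ is real analytic and periodic with mean $\rho(E)$. Let $u_+$ be the
  first component of $\tilde v$ and $u_-=\bar u_+$. By~\eqref{eq:rec} and
  $[\tilde v]=1$,
  \begin{gather}
    \label{eq:bloch}
    c_0(\theta)\e^{\pm\im\phi(\theta)}u_\pm(\theta+\alpha)
    +c_0(\theta-\alpha)\e^{\mp\im\phi(\theta-\alpha)}u_\pm(\theta-\alpha)
    +d(\theta)u_\pm(\theta)=0,\\
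    \label{eq:wr}
    c_0(\theta)\Im\bigl(\e^{\im\phi(\theta)}u_+(\theta+\alpha)
    u_-(\theta)\bigr)=1 .
  \end{gather}

  \emph{Step 2: two approximate solutions.} Put $x=\rho(E)-\int\vartheta$.
  Represent the algebra on $\mathsf L_2(\T)$ by
  $(U\varphi)(\theta)=\e^{\im x}\varphi(\theta+\alpha)$ and
  $V=\e^{2\pi\im\theta}$. By~\eqref{eq:bloch}, the functions
  $\varphi_\pm=u_\pm\e^{\im\chi_\pm}$ would solve $J\varphi_\pm=0$ if
  \begin{equation}\label{eq:coh}
    \chi_\pm(\theta+\alpha)-\chi_\pm(\theta)=\pm\phi-\vartheta-x\pmod{2\pi}.
  \end{equation}
  The right-hand sides have means $0$ and $-2\rho(E)$. By the choice of $E$,
  the second mean is accounted for by a term $2\pi k\theta$ in $\chi_-$ with
  a fixed $k\in\Z$.

  Let $N\to\infty$ through the denominators of the convergents of $\alpha$.
  Then $|\e^{2\pi\im j\alpha}-1|\ge1/N$ for $0<|j|<N$. Solve~\eqref{eq:coh}
  for these Fourier modes only. The functions $\chi_\pm$ so obtained are
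  real, and the error in~\eqref{eq:coh} is $O(\e^{-c_1N})$ for some $c_1>0$.
  On a fixed strip, the modes $|j|\le j_0$ contribute to $\chi_\pm$ a
  quantity independent of $N$, and the others contribute at most
  $CN\e^{-cj_0}$. Hence the periodic part of $\chi_\pm$ is $o(N)$ on that
  strip. It follows that
  \[
    \|\varphi_\pm\|\le C,\qquad\|J\varphi_\pm\|\le C\e^{-c_1N},\qquad
    |\hat\varphi_\pm(n)|\le\e^{o(N)-c|n|}.
  \]
  The matrix with rows $(\varphi_+,\varphi_-)(\theta)$ and
  $(\varphi_+,\varphi_-)(\theta+\alpha)$ has bounded entries.
  By~\eqref{eq:wr}, its determinant has modulus $2/|c_0|+o(1)$. Therefore
  $\|s_+\varphi_++s_-\varphi_-\|\ge c$ for all unit vectors
  $(s_+,s_-)\in\C^2$.

  \emph{Step 3: the other direction.} Apply Lemma~\ref{lem:jacobi} to
  $\Fou^{-1}h$, and apply $\Fou$ to the result. We obtain $\tilde G$ such
  that $\tilde J=\tilde G^*h\tilde G$ contains only the powers $V^{-1},1,V$.
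  In the Fourier basis of $\mathsf L_2(\T)$, $U$ is diagonal and $V$ is a
  shift. So $\tilde J$ is a bounded Jacobi matrix with off-diagonal entries
  of modulus $|b|+O(\delta)$. After a diagonal gauge transformation they are
  positive; call them $b_n$.

  The element $K=G^{-1}\tilde G$ and its inverse lie in $\Alg_{R'}$, and
  $\tilde J=K^*JK$. Let $f_\pm$ be the Fourier sequences of
  $K^{-1}\varphi_\pm$ in the above gauge. With new constants $c,C$ they
  satisfy
  \begin{equation}\label{eq:f}
    c\le\|s_+f_++s_-f_-\|\le C,\quad\|\tilde Jf_\pm\|\le C\e^{-c_1N},\quad
    |f_\pm(n)|\le\e^{o(N)-c|n|}
  \end{equation}
  for all unit vectors $(s_+,s_-)$.

  Consider the Wronskian
  $w(n)=b_n\bigl(f_+(n+1)f_-(n)-f_+(n)f_-(n+1)\bigr)$. It vanishes at
  infinity, and
  \[
    w(n)-w(n-1)=(\tilde Jf_+)(n)f_-(n)-(\tilde Jf_-)(n)f_+(n).
  \]
  By the Schwarz inequality, $|w(n)|\le C\e^{-c_1N}$ for all $n$.

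  Fix a small $\eta>0$. By~\eqref{eq:f}, the norm of $f_\pm$ outside
  $|n|\le\eta N$ tends to zero. So there is $|n_0|\le\eta N$ with
  $|f_+(n_0)|\ge cN^{-1/2}$. Let $f=s_+f_++s_-f_-$, where $(s_+,s_-)$ is a
  unit vector proportional to $(f_-(n_0),-f_+(n_0))$. Then $f(n_0)=0$, and
  the bound on $w(n_0)$ gives $|f(n_0+1)|\le CN^{1/2}\e^{-c_1N}$. The
  transfer matrices of $\tilde J$ and their inverses are bounded by a
  constant $C_1$. Solving the inhomogeneous recursion from $n_0$, we get
  \[
    |f(n)|\le CN\,C_1^{2\eta N}\e^{-c_1N},\qquad|n|\le\eta N .
  \]
  If $2\eta\log C_1<c_1$, then $\|f\|\to0$. This contradicts~\eqref{eq:f} and
  completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} C.~Albrecht et al., \emph{Evidence of Hofstadter's fractal
    energy spectrum in the quantized Hall conductance}, Phys. Rev. Lett.
  \textbf{86} (2001), 147--150.
\bibitem{Av} A.~Avila, \emph{Global theory of one-frequency Schr\"odinger
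    operators}, Acta Math. \textbf{215} (2015), 1--54.
\bibitem{AJ} A.~Avila and S.~Jitomirskaya, \emph{The Ten Martini Problem},
  Ann. of Math. \textbf{170} (2009), 303--342.
\bibitem{AK1} A.~Avila and R.~Krikorian, \emph{Reducibility or nonuniform
    hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math.
  \textbf{164} (2006), 911--940.
\bibitem{AK2} A.~Avila and R.~Krikorian, \emph{Monotonic cocycles}, Invent.
  Math. \textbf{202} (2015), 271--331.
\bibitem{BHJ} S.~Becker, R.~Han and S.~Jitomirskaya, \emph{Cantor spectrum of
    graphene in magnetic fields}, Invent. Math. \textbf{218} (2019),
  979--1041.
\bibitem{BGP} J.~Br\"uning, V.~Geyler and K.~Pankrashkin, \emph{Cantor and
    band spectra for periodic quantum graphs with magnetic fields}, Comm.
  Math. Phys. \textbf{269} (2007), 87--105.
\bibitem{EP} P.~Exner and O.~Post, \emph{Convergence of resonances on thin
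    branched quantum wave guides}, J. Math. Phys. \textbf{48} (2007), 092104.
\bibitem{GJY} L.~Ge, S.~Jitomirskaya and J.~You, \emph{Kotani theory, Puig's
    argument, and stability of the Ten Martini Problem}, preprint (2023).
\bibitem{HS1} B.~Helffer and J.~Sj\"ostrand, \emph{Analyse semi-classique
    pour l'\'equation de Harper (avec application \`a l'\'equation de
    Schr\"odinger avec champ magn\'etique)}, M\'em. Soc. Math. France
  \textbf{34} (1988).
\bibitem{HS3} B.~Helffer and J.~Sj\"ostrand, \emph{Semi-classical analysis
    for Harper's equation III: Cantor structure of the spectrum}, M\'em. Soc.
  Math. France \textbf{39} (1989).
\bibitem{Ho} D.~R.~Hofstadter, \emph{Energy levels and wave functions of
    Bloch electrons in rational and irrational magnetic fields}, Phys. Rev.~B
  \textbf{14} (1976), 2239--2249.
\bibitem{Ko} S.~Kotani, \emph{Ljapunov indices determine absolutely
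    continuous spectra of stationary random one-dimensional Schr\"odinger
    operators}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland,
  1984, 225--247.
\bibitem{KZ} P.~Kuchment and H.~Zeng, \emph{Convergence of spectra of
    mesoscopic systems collapsing onto a graph}, J. Math. Anal. Appl.
  \textbf{258} (2001), 671--700.
\bibitem{La} Y.~Last, \emph{Zero measure spectrum for the almost Mathieu
    operator}, Comm. Math. Phys. \textbf{164} (1994), 421--432.
\bibitem{Pu} J.~Puig, \emph{Cantor spectrum for the almost Mathieu operator},
  Comm. Math. Phys. \textbf{244} (2004), 297--309.
\bibitem{RS} J.~Rubinstein and M.~Schatzman, \emph{Variational problems on
    multiply connected thin strips I}, Arch. Ration. Mech. Anal. \textbf{160}
  (2001), 271--308.
\bibitem{SRW} R.~L.~Schult, D.~G.~Ravenhall and H.~W.~Wyld, \emph{Quantum
    bound states in a classically unbound system of crossed wires}, Phys.
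  Rev.~B \textbf{39} (1989), 5476--5479.
\bibitem{TKNN} D.~J.~Thouless, M.~Kohmoto, M.~P.~Nightingale and M.~den~Nijs,
  \emph{Quantized Hall conductance in a two-dimensional periodic potential},
  Phys. Rev. Lett. \textbf{49} (1982), 405--408.
\end{thebibliography}

\end{document}
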